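\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Existence of stable patterns]{Existence of stable patterns for the magnetic Ginzburg--Landau system in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Casten--Holland--Matano principle says that convexity and nonnegative curvature rule out stable patterns. Jimbo and Sternberg extended it to the Ginzburg--Landau system of superconductivity in convex planar domains.

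We prove that for this system the Riemannian form of the principle fails in dimension three when the Ginzburg--Landau parameter is large. Stable patterns exist for the Neumann problem in strictly convex, positively curved balls which are arbitrarily close to a Euclidean ball. They exist on every closed oriented three-manifold of large size. They also exist, with finite energy, in $\R^3$, so that the abelian Higgs model has stable three-dimensional solitons.

The patterns are vortex links with nonzero signature. The main analytic step is to show that entire minimizers of the non-magnetic energy in $\R^3$ have multiplicity at most one at infinity, with no assumption on their energy growth.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega$ be a smooth bounded domain in a Riemannian manifold $(M,g)$, with outward normal $\nu$. A \emph{pattern} is a non-constant solution of
\begin{equation}\label{eq_scalar}
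\begin{cases}
\Delta u+f(u)=0 & \text{in }\Omega,\\
u_\nu=0 & \text{on }\partial\Omega.
\end{cases}
\end{equation}
Casten--Holland \cite{CH} and Matano \cite{Ma} proved that every pattern in a convex Euclidean domain is unstable. The same holds for gradient systems \cite{JM}. For \eqref{eq_scalar} it also holds on manifolds with nonnegative Ricci curvature and convex or empty boundary \cite{Ji,BPT}.

Ciraolo, Corso and Roncoroni \cite{CCR1,CCR2} obtained related results in which a condition on $f$ replaces stability. In \cite{CCR2} they study weighted degenerate operators, in order to understand how the geometry of the domain controls that of the solutions. After a change of metric, their hypotheses again become a curvature bound and the convexity of the boundary.

In this paper we ask whether such geometric hypotheses exclude stable patterns in the Ginzburg--Landau model of superconductivity, where stable patterns represent permanent currents. For a function $\psi:\Omega\to\C$ and a real one-form $A$ on $M$, set $D_A\psi=d\psi-iA\psi$, $W(\psi)=\frac14(1-|\psi|^2)^2$ and
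\begin{equation}\label{G_def}
G_\Omega(\psi,A)=\int_\Omega\Big(\frac12|D_A\psi|^2+W(\psi)\Big)+\frac{\kappa^2}{2}\int_M|dA|^2 .
\end{equation}
The unit of length is the coherence length, $\kappa$ is the Ginzburg--Landau parameter, and there is no applied field. Critical points solve
\begin{equation}\label{pb_GL}
\begin{cases}
D_A^*D_A\psi=(1-|\psi|^2)\psi & \text{in }\Omega,\\
\kappa^2d^*dA=\mathbf 1_\Omega\langle i\psi,D_A\psi\rangle & \text{in }M,\\
D_A\psi(\nu)=0 & \text{on }\partial\Omega.
\end{cases}
\end{equation}
By a \emph{stable pattern} we mean a solution with $D_A\psi\not\equiv0$ such that
\begin{equation}\label{stable}
G_\Omega(\psi+\phi,A+a)\ge G_\Omega(\psi,A)\quad\text{whenever }\|\phi\|_{C^1}+\|a\|_{C^2}\text{ is small enough}.
\end{equation}
If $M=\R^3$, the perturbations are taken with compact support. In particular, the second variation is nonnegative.

The stable patterns known so far are produced by the domain, either through its topology \cite{RS} or through a neck which traps a vortex line \cite{MSZ}. In the opposite direction, Jimbo and Sternberg \cite{JS} proved that there are none in convex planar domains. At the self-dual value of $\kappa$ there are none on the round two-sphere \cite{Ch}. Our first result shows that dimension three is different. Throughout, $\kappa_0$ is a sufficiently large absolute constant.

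\begin{theorem}\label{teo_ball}
Let $\kappa\ge\kappa_0$ and $0<\alpha<\pi/2$. Let $g_L$ be the round metric of radius $L$ on $M=\Sph^3$, and let $\Omega$ be its ball of radius $\alpha L$ about a point $o$. For a sequence $L\to\infty$ there are metrics $g=g_L+L^{-3}h$ for which \eqref{pb_GL} has a stable pattern. Here $h$ is a fixed smooth tensor in normal coordinates, supported in $B_1(o)$.
\end{theorem}

For large $L$ these metrics have positive sectional curvature, and $\partial\Omega$ is strictly convex. If $\alpha$ is small then $(\Omega,g)$, rescaled to unit size, is as close as we wish in $C^2$ to the Euclidean ball. When there is no boundary, no assumption on the shape of the manifold can exclude stable patterns.

\begin{theorem}\label{teo_closed}
Let $\kappa\ge\kappa_0$ and let $(M,g_0)$ be a closed oriented Riemannian three-manifold. If $L$ is large enough, then \eqref{pb_GL} with $\Omega=M$ and $g=L^2g_0$ has a stable pattern.
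\end{theorem}

The reason is that the patterns need no help from the domain.

\begin{theorem}\label{teo_R3}
Let $\kappa\ge\kappa_0$. Then \eqref{pb_GL} with $\Omega=M=\R^3$ has a smooth stable pattern of finite energy.
\end{theorem}

In all three theorems the vortices are knotted or linked. More precisely, the zero set of a mollification of $\psi$ at a fixed scale is a link with nonzero signature.

Without the magnetic field, Theorem \ref{teo_R3} is impossible by Derrick's scaling argument \cite{De}. Knot solitons are known in the Faddeev--Skyrme model \cite{FN}. They were conjectured for two-component superconductors \cite{BFN}, although numerical work points the other way \cite{JSp}. Those models have a Hopf invariant, whereas finite-energy configurations of \eqref{G_def} in $\R^3$ carry no topological charge. We know of no earlier nontrivial finite-energy solution of \eqref{pb_GL} in $\R^3$, stable or not. We do not settle the case of bounded convex domains with the exactly Euclidean metric; see Section \ref{sect_remarks}.

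\subsection{Strategy of the proof and plan of the paper}
A twisted ring of size $R$, filled with vortices at a fixed density, has energy of order $R^3$. The signature $\sigma$ of its vortex link has order $R^4$. We can therefore penalize a loss of signature with a very small coefficient $\mu$ and still force minimizers to keep most of it. A local modification of $\psi$ changes $\sigma$ by a bounded amount. As $\kappa\to\infty$ and $\mu\to0$, penalized minimizers thus look locally like entire minimizers of
\[
E(\psi;U)=\int_U\frac12|\nabla\psi|^2+W(\psi).
\]
Let $\mathcal M$ be the set of maps $\psi\in H^1_{\rm loc}(\R^3;\C)$, $|\psi|\le1$, which minimize $E$ under compactly supported perturbations. The key fact is the following.

\begin{theorem}\label{teo_entire}
As $R\to\infty$ we have $E(\psi;B_R(x))\le(2\pi+o(1))R\log R$, uniformly in $\psi\in\mathcal M$ and $x\in\R^3$. If $\psi_n\in\mathcal M$ and $R_n\to\infty$, then a subsequence of $\psi_n(R_n\,\cdot)$ converges in $L^2_{\rm loc}$ to $e^{i(d\varphi+c)}$, where $\varphi$ is the angle around a line, $c\in\R$ and $d\in\{-1,0,1\}$.
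\end{theorem}

It follows that the vortices of a penalized minimizer neither cross nor merge. Hence $\sigma$ is locally constant there, and the penalty does not act.

The closest result to Theorem \ref{teo_entire} that we know is due to Sandier and Shafrir \cite{SSh}, who proved that a minimizer with $\liminf E(\psi;B_R)/(R\log R)<2\pi$ is constant. Minimality cannot be dropped, because of the helical solutions of \cite{DDMR}. The comparison between $R^3$ and $R^4$ is the one behind the Vakulenko--Kapitanskii bound \cite{VK}. The stabilizing role of helicity goes back to Woltjer \cite{Wo}, and its relation to the signature to Gambaudo and Ghys \cite{GG}.

Section \ref{sect_entire} contains the proof of Theorem \ref{teo_entire}, and Section \ref{sect_proofs} those of Theorems \ref{teo_ball}--\ref{teo_R3}. Section \ref{sect_remarks} discusses the hypotheses. An asymptotic estimate for the phase is proved in Appendix \ref{appendix}.

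\section{An energy estimate for entire minimizers}\label{sect_entire}
Maps in $\mathcal M$ are smooth, with uniform bounds on all derivatives, and $\mathcal M$ is compact in $C^\infty_{\rm loc}$. For $\psi\in\mathcal M$ and $(t,\omega)\in\R\times\Sph^2$ we set
\[
f(t)=e^{-t}E(\psi;B_{e^t}),\qquad \Psi(t,\omega)=\psi(e^t\omega).
\]
We write $E_\eps$ for the energy with potential $\eps^{-2}W$, on subsets of $\R^3$ or of $\Sph^2$. If $\eps=e^{-t}$, then $f(t)$ is the least value of $E_\eps$ among the extensions of $\Psi(t,\cdot)$ to $B_1$. We fix $q=7/5$. Theorem \ref{teo_entire} rests on the next statement.

\begin{proposition}\label{prop_main}
Let $\gamma\in[1,3]$, $\psi_n\in\mathcal M$ and $T_n\to\infty$. Suppose that $k_n=f_n(T_n)/T_n\ge1$ and
\begin{equation}\label{growth}
f_n(t)\le f_n(T_n)(t/T_n)^\gamma\qquad\text{for }t\ge T_n.
\end{equation}
Then $k_n=2\pi d_n+o(1)$ for some positive integers $d_n$ with $\limsup d_n\le\gamma$.
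\end{proposition}

We use the following known results. In (F1), (F2) and (F5) the maps $\psi,\psi_n$ belong to $\mathcal M$.

\begin{enumerate}
\item[(F1)] \cite{BBO} For each $\delta>0$ there is $\eta>0$ such that $|\psi(x)|\ge1-\delta$ whenever $r\ge1/\eta$ and $E(\psi;B_r(x))\le\eta r\log r$.
\item[(F2)] \cite{CS,BBH} There is $\eta_0>0$ such that, if $r\ge1/\eta_0$ and $E(\psi;B_r(x))\le\eta_0r$, then $\psi=\varrho e^{i\phi}$ in $B_{r/4}(x)$, with $\varrho\ge1/2$ and
$r|\nabla\phi|+r^{3/2}[\nabla\phi]_{C^{1/2}}+r^2|\nabla\varrho|\le C$.
\item[(F3)] \cite{Je}, \cite[Chapter 4]{SS} Let $N$ be fixed, let $t=|\log\eps|$ be large, and let $D\subset\Sph^2$ be a disc of radius at most $1$. Suppose that $E_\eps(v;D)\le t^3$, that $|v|\ge1/2$ within distance $t^{-N}$ of $\partial D$, and that $v$ has degree $d$ on $\partial D$. Then $E_\eps(v;D)\ge\pi|d|(t-C_N\log t)$.
\item[(F4)] \cite{JeS} For $\eps\le1/2$, the norm of $\curl\langle iu,\nabla u\rangle$ in the dual of $C^{1/7}_c(B_1)$ is at most $C(1+E_\eps(u;B_2)/|\log\eps|)$.
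\item[(F5)] \cite{BBO,PS} Let $u_n=\psi_n(R_n\,\cdot)$ with $R_n\to\infty$. Suppose that the densities of $E_{1/R_n}(u_n)/(\pi\log R_n)$ converge to a Radon measure. Then this measure is the sum of a smooth density and of the weight of a stationary rectifiable one-varifold, whose density is at least $1$ on its support. Off that support, $|u_n|\to1$ locally uniformly.
\end{enumerate}

We also need the following estimate, whose proof is in Appendix \ref{appendix}.

\begin{proposition}\label{prop_phase}
Let $u_n=\psi_n(e^{t_n}\cdot)$, with $\psi_n\in\mathcal M$ and $t_n\to\infty$. Suppose that $K_n\ge1$ and $E_{e^{-t_n}}(u_n;B_r)\le K_nrt_n$ for $1\le r\le t_n$. Suppose also that $|u_n|\to1$ locally uniformly off a line, and write $u_n=\varrho_ne^{i(d_n\varphi+h_n)}$ there, with $h_n$ single-valued. Then $|d_n|\le CK_n$, and $\nabla h_n/K_n$ and $\nabla\varrho_n/K_n$ tend to zero in $L^2_{\rm loc}$ off the line.
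\end{proposition}

Our competitors are built with the averaged projection of Hardt, Kinderlehrer and Lin \cite{HKL}.

\begin{lemma}\label{lemma_proj}
Let $\eps\le1/2$, let $w\in H^1(B_1;\C)$ with $|w|\le1$, and let $\xi:B_1\to[0,1]$ satisfy $|\nabla\xi|\le1/\eps$. There is $\tilde w$, equal to $w$ where $\xi=0$, such that
\[
E_\eps(\tilde w;\{\xi>0\})\le C|\log\eps|\int_{\{\xi>0\}}|\nabla w|^2+C\eps^{-2}\int_{\{0<\xi<1\}}W(w)+C .
\]
\end{lemma}

\begin{proof}
For $|y|<1/2$, let $\Pi_y$ be the map $z\mapsto z/\max(|z|,\eps)$ conjugated by $z\mapsto(z-y)/(1-\bar yz)$. On the unit disc we have $|D\Pi_y(z)|\le C/(|z-y|+\eps)$ and $|\Pi_y(z)-z|\le C(1-|z|)$. Moreover $|\Pi_y(z)|=1$ if $|z-y|\ge2\eps$. Averaging in $y$, we find $y$ with
\[
E_\eps(\Pi_y(w);\{\xi>0\})\le C|\log\eps|\int_{\{\xi>0\}}|\nabla w|^2+C.
\]
Take $\tilde w=w+\xi(\Pi_y(w)-w)$.
\end{proof}

Next we record the conservation laws. Let $V=e^{2t}W(\Psi)$ and $\mathsf q=|\Psi_t|^2+2V$. For a smooth function $\zeta$ on $\Sph^2$ set
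\[
I_\zeta(t)=\int_{\Sph^2}\zeta\Big(\frac12|\nabla_\omega\Psi|^2+V-\frac12|\Psi_t|^2\Big),\qquad
P_\zeta(t)=\int_{\Sph^2}\langle\Psi_t,\nabla\zeta\cdot\nabla_\omega\Psi\rangle,
\]
and let $H=I_1$. We denote the trace-free Hessian by $\mathring\nabla^2$.

\begin{lemma}\label{lemma_id}
We have
\begin{align}
I_\zeta'&=\int_{\Sph^2}\zeta\,\mathsf q-P_\zeta,\label{id1}\\
(I_\zeta-P_\zeta)'&=\int_{\Sph^2}\Big(\zeta+\frac12\Delta\zeta\Big)\mathsf q-\int_{\Sph^2}\mathring\nabla^2\zeta(\nabla_\omega\Psi,\nabla_\omega\Psi).\label{id2}
\end{align}
Moreover, for $t\ge1$, $\eps=e^{-t}$ and $v=\Psi(t,\cdot)$,
\begin{gather}
f\le H\le E_\eps(v)\le f+f',\label{fH}\\
f\le Ct\big(\|\nabla v\|_{L^q(\Sph^2)}+\eps E_\eps(v)+1\big),\label{crude}\\
f\le Ct^2.\label{t2}
\end{gather}
In particular $f$ and $H$ are nondecreasing.
\end{lemma}

\begin{proof}
The equation reads $\Psi_{tt}+\Psi_t+\Delta_\omega\Psi=e^{2t}\nabla W(\Psi)$. Testing it with $\zeta\Psi_t$ gives \eqref{id1}. Testing it with $\nabla\zeta\cdot\nabla_\omega\Psi$ gives
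\[
P_\zeta'+P_\zeta=\int\mathring\nabla^2\zeta(\nabla_\omega\Psi,\nabla_\omega\Psi)-\frac12\int\mathsf q\,\Delta\zeta,
\]
and \eqref{id2} follows. Since $H'=\int\mathsf q$, an integration gives $e^tH=e^tf+2\int_{B_{e^t}}W(\psi)$. Together with $f+f'=E_\eps(v)+\frac12\int|\Psi_t|^2$, this proves \eqref{fH}.

The Dirichlet-to-Neumann map is bounded from $W^{1,q}$ to $L^q$ and annihilates constants. As $|v|\le1$, the harmonic extension of $v$ has Dirichlet integral at most $C\|\nabla v\|_{L^q}$. Rescale it to $B_{1-\eps}$, extend it by $v(x/|x|)$, and apply Lemma \ref{lemma_proj} with $\xi=\min(1,(1-|x|)/\eps)$. This gives \eqref{crude}.

Since $E_\eps(v)\le C\eps^{-2}$, we deduce that $f\le Ct(\sqrt{f+f'}+1)$. If $f(t_0)/t_0^2$ were large, we would have $f'\ge cf^2/t_0^2$ on $[t_0,t_0+1]$, and $f$ would blow up in this interval. This proves \eqref{t2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_main}]
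We drop the index $n$ and set $\Lambda=\log T$ and $s=T^{-N}$. Here $N$ is a large absolute constant, on which the constants $C$ may depend. By \eqref{t2} we have $k\le CT$, and \eqref{growth} gives
\begin{equation}\label{increment}
f(T+\tau)-f(T)\le(\gamma+o(1))k\tau\qquad(0\le\tau\le6\Lambda^4).
\end{equation}
Applying \eqref{fH} at a point of $[T+\tau,T+2\tau]$ where $f'\le Ck$, we get
\begin{equation}\label{average}
\int_T^{T+\tau}(f'+H')\le Ck\tau\qquad(0\le\tau\le3\Lambda^4).
\end{equation}

\emph{Step 1: choice of a sphere.}
Call $(t,\omega)$ bad if $E(\psi;B_{se^t}(e^t\omega))>\eta_0se^t$. By \eqref{t2} and Vitali's lemma, the bad points over any unit subinterval of $[T,2T]$ are covered by $CT^2/s$ balls of radius $Cs$ in $\R\times\Sph^2$. By Fubini's theorem and \eqref{average}, there is $a\in[T+\Lambda^2,T+2\Lambda^2]$ such that
\[
f'(a)+H'(a)\le Ck
\]
and at most $CT^2$ of these balls meet $\{t=a\}$. Put $\eps=e^{-a}$ and $v=\Psi(a,\cdot)$. Then
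\begin{equation}\label{sphere}
E_\eps(v)\le f(a)+Ck\le CkT .
\end{equation}

Enlarge the corresponding discs on $\Sph^2$ by $3s$ and merge those which meet. We obtain disjoint discs $D_i$ of radius at least $3s$, whose radii add up to at most $CT^2s$. All bad points lie in these discs, at distance at least $2s$ from their boundaries. Let $D_i^-$ be $D_i$ with its radius decreased by $s$. Then (F2) applies at every point outside $\bigcup D_i^-$.

Let $\deg_i$ be the degree of $v$ on $\partial D_i$. These degrees add up to zero, and we set $2d=\sum|\deg_i|$. By (F3) and \eqref{sphere},
\begin{equation}\label{lower}
E_\eps(v;D_i)\ge\pi|\deg_i|(a-C\Lambda),\qquad d\le Ck .
\end{equation}
Define
\[
Q=\int_{\Sph^2\setminus\bigcup D_i}|\nabla v|^2,\qquad \mathcal R=k^2\Lambda+Q .
\]
For $N$ large, H\"older's inequality gives $\|\nabla v\|_{L^q}\le C\sqrt Q+1$. Hence \eqref{crude} yields
\begin{equation}\label{Qlow}
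k^2\le C(Q+1).
\end{equation}

\emph{Step 2: comparison with straight vortices.}
List the centers of the discs of positive degree as $p_1,\dots,p_d$ and those of negative degree as $n_1,\dots,n_d$, with multiplicity and in any order. We claim that
\begin{equation}\label{upper}
f(a)\le\pi a\sum_{j=1}^d|p_j-n_j|+C\mathcal R .
\end{equation}

Let $r_j$ be the distance from the line through $p_j$ and $n_j$. Let $\varphi_j$ be the angle around this line, oriented so that $e^{i\varphi_j}|_{\Sph^2}$ has degree $1$ at $p_j$. The set $\{r_j<\rho\}\cap\Sph^2$ has area at most $C\rho^{3/2}$. Thus $1/r_j$ is uniformly bounded in $L^p(\Sph^2)$ for each $p<3/2$.

Outside $\bigcup D_i^-$ we can write $v/|v|=e^{ih}\prod e^{i\varphi_j}$, with $h$ single-valued and $|\nabla h|\le2|\nabla v|+\sum1/r_j$. Extend $h$ from each annulus $D_i\setminus D_i^-$ to $D_i$. The ratio of radius to width is at most $CT^2$, so the extension multiplies the $L^q$ norm of the gradient by a power of $T$ independent of $N$. The annuli have total area at most $CT^4s^2$. For $N$ large, H\"older's inequality therefore gives $\|\nabla h\|_{L^q(\Sph^2)}\le C(\sqrt Q+k)$. The harmonic extension, still denoted by $h$, satisfies
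\begin{equation}\label{hbound}
\|\nabla h\|_{L^{21/10}(B_1)}\le C(\sqrt Q+k)\le CT .
\end{equation}

Let $w_j$ be the translate of $\min(1,r_j/\eps)e^{i\varphi_j}$ by a vector $y_j\in B_s$, and set $w=e^{ih}\prod w_j$. The length of a chord of $B_1$ is $\frac12$-H\"older continuous under translation. Hence
\[
\frac12\int_{B_1}|\nabla w_j|^2\le\pi a|p_j-n_j|+C,\qquad \eps^{-2}\int_{B_1}W(w)\le Cd.
\]
The average of $|\nabla w_j|$ over $y_j$ is at most $C/(r_j+s)$, and the square of this function has integral at most $C\Lambda$. Averaging the cross terms in $(|\nabla h|+\sum|\nabla w_j|)^2$ over independent $y_j$, we find a choice for which
\[
E_\eps(w;B_1)\le\pi a\sum|p_j-n_j|+C\mathcal R .
\]

It remains to correct the boundary values. Since $|w_j-e^{i\varphi_j}|\le Cs/r_j$, we have $\|w-v\|^2_{L^2(\Sph^2)}\le CT^2s$. Let $\rho=\sqrt s$ and $U=\{1-3\rho<|x|<1\}$. Any line meets $U$ in a set of length at most $C\sqrt\rho$. With \eqref{hbound}, this gives
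\[
\int_U|\nabla w|^2\le CT^2\rho^{1/21}+CT^3\sqrt\rho .
\]
Interpolate linearly in $|x|$ between $w$, for $|x|\le1-2\rho$, and $v(x/|x|)$, for $|x|\ge1-\rho$. By Poincar\'e's inequality along rays, the Dirichlet integral of the new map on $U$ is at most
\[
C\int_U|\nabla w|^2+CT^2\rho+CT^2s/\rho\le 1/T
\]
for $N$ large. Now apply Lemma \ref{lemma_proj} with $\xi=1$ on the middle layer of $U$ and $\xi=0$ outside $U$. This proves \eqref{upper}.

We combine \eqref{sphere}, \eqref{lower} and \eqref{upper}, and use that $2-|p-n|\ge\frac14|p+n|^2$ on $\Sph^2$. The result is
\begin{equation}\label{quantized}
|f(a)-2\pi da|+|E_\eps(v)-2\pi da|\le C\mathcal R,\qquad \sum_j|p_j+n_j|^2\le C\mathcal R/T .
\end{equation}
This holds for every ordering of the $n_j$. If $d\geq 1$, averaging over the orderings gives an index $l$ with $\sum_j|p_j+n_l|^2\le C\mathcal R/T$. We rotate so that $n_l=-e_3$. Then
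\begin{equation}\label{poles}
\sum_j\big(|p_j-e_3|^2+|n_j+e_3|^2\big)\le C\mathcal R/T .
\end{equation}

Let $(\vartheta,\varphi)$ be spherical coordinates with axis $e_3$. Fix a smooth even convex function $\beta$ with $\beta(y)=|y|$ for $|y|\ge1/2$, and put
\[
\zeta=1-\beta(\cos\vartheta),\qquad m(t)=\int_{\Sph^2}\zeta\Big(\frac12|\nabla_\omega\Psi|^2+V\Big).
\]
Then $0\le\zeta\le1$, $\zeta$ is comparable to $\sin^2\vartheta$, and $|\nabla\zeta|^2\le C\zeta$. By \eqref{quantized}, the energy of $v$ not accounted for in \eqref{lower} is at most $C\mathcal R$. So \eqref{poles} gives
\begin{equation}\label{ma}
m(a)\le C\mathcal R=C(k^2\Lambda+Q).
\end{equation}

\emph{Step 3: comparison with a deformation of $v$.}
Identify $\Sph^2\setminus\{\pm e_3\}$ conformally with the flat cylinder $\C/2\pi i\mathbb Z$. Choose a cutoff $\xi$ with $|\nabla\xi|\le C/s$. We take $\xi=0$ on the discs $D_i^-$ and on the polar caps of radius $s/2$, and $\xi=1$ outside the discs $D_i$ and the caps of radius $s$. By (F2), $\int\xi|\nabla v|^2\ge Q-C$. On the support of $\xi$ we write locally $v=\varrho e^{i\phi}$ and define, in the flat metric,
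\[
\mathsf S=\xi\,\frac{\nabla\phi\otimes\nabla\phi-\frac12|\nabla\phi|^2\mathrm{Id}}{1+|\nabla\phi|^2}.
\]
We have $|\mathsf S|\le\xi$, and $\mathsf S$ is supported in $\{|\mathrm{Re}\,z|\le C\Lambda\}$. By (F2), its $C^{1/2}$ norm is at most $T^C$, and
\[
\mathsf S(\nabla v,\nabla v)\ge\tfrac12\xi(|\nabla v|^2-2).
\]

Let $Y$ be a vector field such that the trace-free symmetric part of $DY$ is $\mathsf S$. This is a $\bar\partial$-equation, and we solve it by convolution with $\frac1{2\pi}\coth(z/2)$. Splitting the singular integral for $DY$ at a negative power of $T$, we get $|Y|+|DY|\le C\Lambda$.

For $0\le\lambda\le c/\Lambda$, the map $\Phi=\mathrm{id}+\lambda Y$ is a diffeomorphism of the cylinder. The matrix $\det D\Phi\,(D\Phi^TD\Phi)^{-1}$ equals $\mathrm{Id}$ when $D\Phi$ is conformal. In general it therefore equals $\mathrm{Id}-2\lambda\mathsf S+O(\lambda^2\Lambda\xi)$. If $c$ is small, the maps $v_\lambda=v\circ\Phi^{-1}$ thus satisfy
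\[
\int|\nabla v_\lambda|^2\le\int|\nabla v|^2-\frac\lambda2Q+C .
\]
The spherical area element is $\sin^2\vartheta$ times the flat one, and $\Phi$ distorts it by a bounded factor. Hence
\[
\eps^{-2}\int_{\Sph^2}W(v_\lambda)\le CH'(a)\le Ck,\qquad \int_{\Sph^2}|\partial_\lambda v_\lambda|^2\le C\Lambda^2m(a).
\]
The competitor $x\mapsto v_{\lambda(1-|x|)}(x/|x|)$ now gives
\[
f(a)\le E_\eps(v)-\frac\lambda8Q+Ck+C\lambda^2\Lambda^2m(a).
\]
Take $\lambda=c\Lambda^{-1}\sqrt{k/(k+m(a))}$ and use \eqref{sphere}. We obtain $Q\le C\Lambda\sqrt{k(k+m(a))}$. By \eqref{ma} this implies $Q\le Ck^{3/2}\Lambda^2$. Together with \eqref{Qlow}, we conclude that
\begin{equation}\label{polylog}
k\le C\Lambda^4,\qquad m(a)+\mathcal R\le Ck^2\Lambda^2 .
\end{equation}
Now \eqref{quantized} gives $k=2\pi d+o(1)$, and in particular $d\ge1$. By \eqref{poles}, $v$ has degree $\pm d$ on the parallels near the equator which avoid the discs.

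\emph{Step 4: a virial inequality.}
Write $I=I_\zeta$ and $P=P_\zeta$. From the definitions,
\begin{equation}\label{IP}
m-\tfrac12H'\le I\le m,\qquad |P|\le C\sqrt{mH'} .
\end{equation}
So \eqref{id1} gives $|I'|\le CH'+C\sqrt{I_+H'}$. We integrate from $a$ and use \eqref{average} and \eqref{polylog}. This shows that $I_+\le\Lambda^C$ on $[T,T+3\Lambda^4]$. Hence the integral of $m+H'$ over this interval is at most $\Lambda^C$.

Let $t$ be any point of $[a,T+2\Lambda^4]$, depending on $n$. On each compact set off the axis, $\psi(e^t\cdot)$ has energy $O(\Lambda^C)=o(T)$. By (F1), its modulus tends to $1$ there. By continuity in $t$, its degree around the axis is $\pm d$. Proposition \ref{prop_phase} applies with $K=Ck$. Now
\[
\mathring\nabla^2\zeta(\nabla_\omega\Psi,\nabla_\omega\Psi)=\tfrac12\beta''(\cos\vartheta)\big(|\Psi_\varphi|^2-\sin^2\vartheta\,|\Psi_\vartheta|^2\big)
\]
and $\int\beta''=2$. It follows that the integral of this expression over $[t,t+1]\times\Sph^2$ is $2\pi d^2+o(k^2)$, uniformly in $t$. The integral of its absolute value is $O(k^2)$. Also, with $y=\cos\vartheta$,
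\[
\zeta+\tfrac12\Delta\zeta=1-(\beta-y\beta')-\tfrac12(1-y^2)\beta''\le1 .
\]

Choose $b\in[T+\Lambda^4,T+2\Lambda^4]$ with $f'(b)+H'(b)\le Ck$. By \eqref{IP} and \eqref{polylog}, $(I-P)(b)\ge-Ck$ and $(I-P)(a)\le Ck^2\Lambda^2$. Integrating \eqref{id2} over $[a,b]$, and then using \eqref{fH} and \eqref{increment}, we find
\begin{align*}
(2\pi d^2-o(k^2))(b-a)&\le H(b)-H(a)+Ck^2\Lambda^2\\
&\le(\gamma+o(1))k(b-T)+Ck^2\Lambda^2 .
\end{align*}
Since $k=2\pi d+o(1)$ and $b-a\sim b-T\ge\Lambda^4$, we conclude that $d\le\gamma+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_entire}]
Suppose that $t_n\to\infty$ and $f_n(t_n)\ge t_n$. By \eqref{t2}, the function $f_n(t)/t^3$ attains its maximum over $[t_n,\infty)$ at some $T_n$, and $f_n(t_n)/t_n\le f_n(T_n)/T_n$. Proposition \ref{prop_main} with $\gamma=3$ shows that these quotients are bounded. Hence $f\le Ct$ for $t\geq 1$, uniformly on $\mathcal M$. We can now repeat the argument with $\gamma=3/2$. This gives $d_n=1$ for large $n$ and proves the energy bound.

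Let $u_n=\psi_n(R_n\,\cdot)$. A limit measure as in (F5) gives mass at most $2r$ to every ball of radius $r$. So equality holds in the monotonicity formula at every point of the support of the varifold. The support is then a cone about each of its points, and it is therefore empty or a line. In the first case we choose any line.

Proposition \ref{prop_phase} applies with $K_n$ bounded. It gives $u_n\to e^{i(d\varphi+c)}$ in $L^2_{\rm loc}$ along a subsequence. Finally, apply (F3) on the spheres of radius $r\in[1/4,1]$ about a point of the line. Comparing with the energy bound gives $\frac34|d|\le1$.
\end{proof}

\section{Proof of the main theorems}\label{sect_proofs}
We first attach a link to each configuration. For a complex function $u$ let
\[
\tau_A(u)=|u|+\text{(the smaller singular value of $D_Au:T_xM\to\R^2$)},
\]
and write $\tau=\tau_0$. If $\tau_A(u)>0$ on a closed oriented manifold, then $u^{-1}(0)$ is an oriented link. Its isotopy class is unchanged when we add to $u$ a function $p$ with $|p|+|D_Ap|<\tau_A(u)$.

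Fix a radial mollifier $\chi\ge0$ supported in $B_1$, with $\chi(0)>0$, and let $\chi_\ell=\ell^{-3}\chi(\cdot/\ell)$. Let $\mathcal M_0$ consist of the constants of modulus one and of the maps $\mathsf L/\sqrt{1+|\mathsf L|^2}$, where $\mathsf L:\R^3\to\C$ is affine with both singular values in $[1/C_0,C_0]$. The absolute constant $C_0$ comes from the explicit map in Lemma \ref{lemma_test}.

\begin{lemma}\label{lemma_trans}
There are $\ell\ge1$ and $\eta\in(0,1/8)$ such that $\tau(\chi_\ell*\psi)\ge3\eta$ in $\R^3$ for every $\psi\in\mathcal M\cup\mathcal M_0$. If $\psi\in\mathcal M_0$, then $\tau>0$ for every convex combination of $\psi$ and $\chi_\ell*\psi$.
\end{lemma}

\begin{proof}
The non-constant maps in $\mathcal M_0$, and the non-constant limits in Theorem \ref{teo_entire}, have the form $\nabla\Gamma\circ\mathsf L$, with $\Gamma(z)=\sqrt{1+|z|^2}$ or $\Gamma(z)=|z|$. Mollification replaces $\Gamma$ by a smooth even convex function with positive definite Hessian at $0$. The gradient of such a function has a single zero, which is nondegenerate. This class of functions is convex, and the last assertion follows.

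By Theorem \ref{teo_entire} and translation invariance, there is $\ell$ such that $\tau(\chi_\ell*\psi)>0$ for every $\psi\in\mathcal M$. Indeed, degenerate zeros for $\ell_n\to\infty$ would give a degenerate zero of $\chi*e^{i(d\varphi+c)}$. The uniform bound follows because $\mathcal M\cup\mathcal M_0$ is compact in $C^1_{\rm loc}$ and translation invariant.
\end{proof}

From now on $\kappa$ is large and $(M,g)$ is a closed oriented three-manifold. We assume that every ball of radius $\kappa^9$, rescaled to unit size, is $1/\kappa$-close in $C^4$ to the Euclidean ball in normal coordinates. The metrics in Theorems \ref{teo_ball} and \ref{teo_closed} satisfy this for $L$ large. Let $\mathcal A$ be the set of pairs $\psi\in H^1(M;\C)$, $A\in C^{1,1/2}$ such that
\[
|\psi|\le1,\qquad G_M(\psi,A)\le\kappa^7,\qquad |d^*dA|\le\kappa^{-11/6}.
\]
For such a pair, the interior estimate for the closed form $dA$, on balls of radius $r=\kappa^{26/15}$, gives
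\[
|dA|\le C\big(r\kappa^{-11/6}+r^{-3/2}\kappa^{5/2}\big)\le C\kappa^{-1/10}.
\]
Consequently, on every ball of radius $r\le\kappa$ there is a gauge in which
\begin{equation}\label{gauge}
\|A\|_{C^{1,1/2}(B_r(x))}\le C(r)\kappa^{-1/10}.
\end{equation}
We call it a local gauge. Define the gauge-covariant mollification
\[
S_A\psi(x)=\int_{T_xM}\chi_\ell(y)\exp\Big(-i\int_{[x,\exp_xy]}A\Big)\psi(\exp_xy)\,dy,
\]
where $A$ is integrated along the geodesic. In a local gauge and in normal coordinates, $S_A\psi$ is bounded in $C^{1,1/2}$. Moreover $S_A\psi-\chi_\ell*\psi\to0$ in $C^1$ as $\kappa\to\infty$. By Poincar\'e's inequality,
\begin{equation}\label{zero_energy}
|S_A\psi(x)|\le\tfrac12\quad\Longrightarrow\quad\int_{B_\ell(x)}|D_A\psi|^2+W(\psi)\ge c .
\end{equation}
Thus $\{|S_A\psi|\le1/2\}$ is covered by $C\kappa^7$ unit balls.

We use the following properties of the signature of oriented links in $\R^3$ \cite{Mu,Br}. It is an isotopy invariant, it is additive under split union, it vanishes on unlinks, and it changes sign under reflection. An oriented band move changes it by at most $1$. For the torus link $T(N,N)$ its absolute value is $(\frac12+o(1))N^2$.

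A link in $M$ which is covered by $\kappa^8$ unit balls lies, after merging these balls, in a union of disjoint coordinate balls. We define its signature as the sum of the signatures of the pieces. By additivity this does not depend on the balls. All links below are of this kind.

Call $(\psi,A)\in\mathcal A$ \emph{regular} if $\tau_A(S_A\psi)>\eta$ on $M$. The next proof uses a qualitative form of Donaldson's coloring argument \cite{Do}.

\begin{lemma}\label{lemma_sigma}
There is a function $\sigma:\mathcal A\to\mathbb Z$ with the following properties.
\begin{enumerate}
\item[(i)] If $(\psi,A)$ is regular, then $\sigma(\psi,A)$ is the signature of $(S_A\psi)^{-1}(0)$.
\item[(ii)] For each $r$ there is $C(r)$, independent of $M$ and of $\kappa\geq C(r)$, such that $|\sigma(\psi,A)-\sigma(\psi',A)|\le C(r)$ whenever $\psi=\psi'$ outside a ball of radius $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
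Take a maximal $1$-separated set in $M$. Color it with an absolute number $n_0$ of colors, so that points of the same color are at distance at least $10$. For each $A$, fix a local gauge on the ball of radius $3$ about each point.

Transversality is open and dense in $C^1$. So, given a compact set $\mathcal K\subset C^1(\overline B_2)$ and $\eps>0$, there are $\eta'>0$ and a finite list of functions $p\in C_c^\infty(B_2)$, with $\|p\|_{C^1}\le\eps$, having this property: for each $u\in\mathcal K$, some $p$ in the list satisfies $\tau(u+p)\ge\eta'$ on $\overline B_1$.

Start from $S_A\psi$ and treat the colors in turn. At each point of the current color add, in the local gauge, the first suitable $p$ in the list. At each stage $\mathcal K$ is a fixed bounded subset of $C^{1,1/2}$. We take $\eps$ small compared with $\eta/n_0$ and with the transversality already obtained. The result is a function $u$, uniformly bounded in $C^{1,1/2}$ in the local gauges, such that
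\[
|u-S_A\psi|+|D_A(u-S_A\psi)|\le\eta,\qquad \tau_A(u)\ge\eta_1>0 .
\]
All these constants are absolute. Let $\sigma(\psi,A)$ be the signature of $u^{-1}(0)$. Then (i) holds.

In the situation of (ii), the functions $u$ and $u'$ agree outside a ball $B_\rho$ with $\rho=r+C$. Suppose that the difference of signatures is unbounded along a sequence $u_n,u_n'$. In local gauges and oriented normal coordinates, a subsequence converges in $C^1(\overline B_{\rho+2})$ to two transversal maps which agree outside $B_\rho$. Take close smooth approximations $v,v'$ of these limits which agree outside $B_{\rho+1/2}$.

Using a cutoff, we replace $u_n,u_n'$ by $v,v'$ in $B_{\rho+1}$. For large $n$ this does not change the isotopy classes of the zero sets. Now fix a generic homotopy from $v$ to $v'$ which is constant near $\partial B_{\rho+1}$. Along it the zero set undergoes finitely many births and deaths of small circles and finitely many oriented band moves. Their number bounds the difference of signatures for all large $n$, a contradiction.
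\end{proof}

We shall often use the following consequence of (i). If $\tau_A(S_A\psi)\ge2\eta$ and $(\psi',A')\in\mathcal A$ satisfies
\begin{equation}\label{close}
\sup_x\|\psi'-\psi\|_{L^1(B_\ell(x))}+\|A'-A\|_{C^1}\le c,
\end{equation}
then $(\psi',A')$ is regular and $\sigma(\psi',A')=\sigma(\psi,A)$.

\begin{lemma}\label{lemma_test}
There is $(\psi_0,A_0)\in\mathcal A$ with $G_M(\psi_0,A_0)\le C\kappa^{27/4}$ and $\sigma_0:=\sigma(\psi_0,A_0)\ge\kappa^7/3$.
\end{lemma}

\begin{proof}
Let $n=\lfloor\kappa^{7/4}\rfloor$, $N=n^2$ and $R=n\sqrt\kappa$. In a coordinate ball take a circle of radius $10R$. Let $r$ be the distance from it, and let $\vartheta_1,\vartheta_2$ be the meridian and longitude angles. Extend $e^{i\vartheta_1}$ from $\{r\le3R\}$ to a smooth unimodular function of $x/R$ on the complement of the circle, equal to $1$ outside $B_{20R}$.

Fix a smooth nondecreasing function $\lambda$ with $\lambda=0$ on $(-\infty,1/4]$, $\lambda=1$ on $[3/4,\infty)$, $\lambda(1/2)=1/2$ and $\lambda'(1/2)>0$. Put $y=(r-R)/\sqrt\kappa$ and $z=e^{in(\vartheta_1-\vartheta_2)}$. Define
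\[
U=e^{iN\vartheta_2}z^l\big(1-\lambda(y-l)+\lambda(y-l)z\big)\quad\text{for }l\le y\le l+1,\quad l=0,\dots,n-1,
\]
with $U=e^{iN\vartheta_2}$ for $y\le0$ and $U=e^{iN\vartheta_1}$ for $y\ge n$. The zeros of $U$ are given by $y=l+1/2$ and $z=-1$. They form $N$ coherently oriented $(1,1)$-curves on nested tori, that is, a torus link $T(N,N)$. After a reflection if necessary, its signature is at least $\kappa^7/3$.

Let $\bar y(r)$ be the mollification of $\min(y_+,n)$ at length $\kappa^{9/10}$, and set
\[
\psi_0=\frac{U}{\sqrt{|U|^2+1/\kappa}}\sqrt{1+1/\kappa},\qquad A_0=N\,d\vartheta_2+n\bar y\,(d\vartheta_1-d\vartheta_2).
\]
This pair equals $(1,0)$ outside $B_{20R}$. We have $|dA_0|\le C/\kappa$ and $|d^*dA_0|\le C\kappa^{-19/10}$. Near any point, use the gauge which removes the factor $e^{iN\vartheta_2}z^l$. There $A_0=O(\kappa^{-1/10})$ in $C^1$, and $U$ varies on the length scale $\sqrt\kappa$, with uniformly nondegenerate zeros on that scale. So the energy density is bounded and $G_M(\psi_0,A_0)\le CR^3\le C\kappa^{27/4}$.

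In the same gauges, every local limit of $\psi_0$ as $\kappa\to\infty$ belongs to $\mathcal M_0$, and the convergence is in $C^1_{\rm loc}$. By Lemma \ref{lemma_trans}, the pair is regular for large $\kappa$, and the segment from $\psi_0$ to $S_{A_0}\psi_0$ consists of transversal maps. Hence $\sigma_0$ is the signature of $U^{-1}(0)$.
\end{proof}

We now set up the penalized problem. Let $\Omega=M$, or let $\Omega$ be as in Theorem \ref{teo_ball}. Put
\[
\mathcal O(\psi,A)=\int_{M\setminus\Omega}\frac12|D_A\psi|^2+W(\psi).
\]
Given $0<\delta\le1/\kappa$, fix a convex $C^1$ function $\Theta$ with $\Theta=0$ on $[0,\delta^2]$ and $\Theta'=1$ on $[2\delta^2,\infty)$. Let $\mu=\kappa^{-1/5}$. For an integer $0\le j\le\sigma_0$ define
\[
\widehat G=G_\Omega+\Theta(\mathcal O),\qquad \mathcal F=\widehat G+\mu(j-\sigma)_+ .
\]
Note that $G_M-2\delta^2\le\widehat G\le G_M$, and that $\widehat G=G_M$ if $\Omega=M$.

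\begin{proposition}\label{prop_min}
For $\kappa\ge\kappa_0$, the functional $\mathcal F$ has a minimizer in $\mathcal A$. Every minimizer is a critical point of $G_\Omega+\theta\,\mathcal O$, where $\theta=\Theta'(\mathcal O)\in[0,1]$, and satisfies
\[
\tau_A(S_A\psi)\ge2\eta,\qquad G_M\le C\kappa^{27/4},\qquad |d^*dA|\le C\kappa^{-2},\qquad |D_A\psi|\le C\ \text{ in }\Omega .
\]
Moreover $\widehat G(\psi+\phi,A+a)\ge\widehat G(\psi,A)$ whenever $\|\phi\|_{C^1}+\|a\|_{C^2}\le\kappa^{-2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma_test}, pairs with $\mathcal F\le\inf\mathcal F+1/\kappa$ have $G_M\le C\kappa^{27/4}$. We claim that they also have $\tau_A(S_A\psi)\ge2\eta$ if $\kappa$ is large.

Suppose that this fails at points $x_n$, with $\kappa_n\to\infty$. We work in normal coordinates and local gauges on balls about $x_n$ of slowly increasing radii. Truncating $|\psi|$ at $1$ does not increase the energy. So Lemma \ref{lemma_sigma}(ii) gives
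\[
G_M(\psi_n,A_n)\le G_M(\psi',A_n)+C(r)\mu_n+3/\kappa_n
\]
for every $\psi'$ which agrees with $\psi_n$ outside $B_r$. Comparison with the $D_{A_n}$-harmonic replacement shows that $\psi_n$ is bounded in $H^1_{\rm loc}$. Taking $\psi'=\psi_n+\phi$ and passing to the limit, we see that any weak limit belongs to $\mathcal M$. This contradicts Lemma \ref{lemma_trans}, and the claim is proved.

Take a minimizing sequence. Its terms are eventually regular, so gauge changes do not affect $\sigma$. In the Coulomb gauge, with the harmonic part of $A$ bounded, a subsequence converges weakly in $H^1$ and strongly in $L^2\times C^1$. The limit lies in $\mathcal A$, and $\sigma$ converges by \eqref{close}. So the limit $(\psi,A)$ is a minimizer.

By \eqref{close} and truncation, $\psi$ can be varied freely. This gives the equation for $\psi$, with weight $1$ in $\Omega$ and weight $\theta$ outside. Elliptic estimates in the gauges \eqref{gauge} bound $D_A\psi$ in $\Omega$, and also outside if $\theta>0$. They are uniform in $\theta$: after flattening $\partial\Omega$ and reflecting, $\psi_{\rm in}+\theta\psi_{\rm out}$ satisfies a Neumann condition and $\psi_{\rm in}-\psi_{\rm out}$ a Dirichlet condition. Therefore the current
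\[
J=(\mathbf 1_\Omega+\theta\mathbf 1_{M\setminus\Omega})\langle i\psi,D_A\psi\rangle
\]
satisfies $|J|\le C$. We may add any small closed form to $A$, so $J$ is orthogonal to closed forms. Hence there is $A'\in C^{1,1/2}$ with $\kappa^2d^*dA'=J$.

Since $|d^*dA'|\le C\kappa^{-2}<\kappa^{-11/6}$, the pair $(\psi,A+t(A'-A))$ lies in $\mathcal A$ for small $t>0$ and has the same $\sigma$. Differentiating at $t=0$ gives
\[
0\le\kappa^2\int\langle dA,d(A'-A)\rangle-\int\langle J,A'-A\rangle=-\kappa^2\int|d(A'-A)|^2 .
\]
Thus $\kappa^2d^*dA=J$.

Finally, suppose that a perturbation as in the statement lowered $\widehat G$. After truncation it would lie in $\mathcal A$ and satisfy \eqref{close}. This contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_closed}]
Apply Proposition \ref{prop_min} with $\Omega=M$ and $j=\sigma_0$. The minimizer solves \eqref{pb_GL} and satisfies \eqref{stable}. By Lemma \ref{lemma_test},
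\[
\sigma(\psi,A)\ge\sigma_0-C\kappa^{27/4}/\mu\ge\kappa^7/4 .
\]
So $S_A\psi$ has a nondegenerate zero, which is impossible if $D_A\psi\equiv0$.
\end{proof}

For the remaining two theorems we fix $\kappa\ge\kappa_0$ and allow constants to depend on it. We recall a standard decay estimate (cf.\ \cite{JT}). Consider a solution of bounded energy with $|\psi|\ge3/4$ in a spherical shell. In the gauge where $\psi=\varrho>0$ it satisfies
\begin{equation}\label{massive}
\kappa^2d^*dA+\varrho^2A=0,\qquad -\Delta(1-\varrho)+\varrho(1+\varrho)(1-\varrho)=\varrho|A|^2 .
\end{equation}
Test these equations with $A$ and $1-\varrho$, multiplied by exponential weights, and use interior estimates. It follows that $A$, $1-\varrho$ and their derivatives decay exponentially with the distance from the boundary of the shell. In particular, the solution can be cut off to $(1,0)$ in the middle of the shell with exponentially small errors.

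Let $L\to\infty$ along a sequence and put $\delta=L^{-3}$. Write $\mathcal F^0_L$ for the functional on the round sphere with $\Omega=M$. Write $\mathcal F_L$ for the functional associated with the ball $\Omega$ of Theorem \ref{teo_ball} and a metric $g_L+\delta h$, where $h$ is fixed. The bounds in Proposition \ref{prop_min} leave room in all the constraints, and minimizers have uniform smooth bounds near $o$. So a minimizer of either functional is admissible for the other, with the same $\sigma$. In particular, $\min\mathcal F_L-\min\mathcal F_L^0\to0$.

\begin{lemma}\label{lemma_one}
After passing to a subsequence, there is $j\in\{1,\dots,\sigma_0\}$, independent of $h$ and $\alpha$, with the following property. Minimizers of $\mathcal F_L^0$ or of $\mathcal F_L$ converge locally, up to subsequences, gauges and a choice of centers, to a solution in $\R^3$ whose link has signature at least $j$. Their energies $G_M$ converge to its energy.
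\end{lemma}

\begin{proof}
We may assume that the limits
\[
\mathcal D(j)=\lim_L\big(\mu j-\min\mathcal F^0_L\big)=\lim_L\max_{\mathcal A}\big(\mu\min(\sigma,j)-G_M\big)
\]
exist for $0\le j\le\sigma_0$. They are nonnegative, $\mathcal D(0)=0$, and $\mathcal D(\sigma_0)>0$ by Lemma \ref{lemma_test}. Let $j$ be the least integer with $\mathcal D(j)>0$.

The links of the minimizers are covered by a bounded number of unit balls. Along a subsequence they split into finitely many clusters of bounded diameter, whose mutual distances diverge. About the $i$-th cluster the pairs converge to a pair on $\R^3$, with energy $G_i$ and with a link of signature $\sigma_i$. This pair solves \eqref{pb_GL} in $\R^3$, because $(1-\theta)\mathcal O\le2\delta^2\to0$. We have $\sum\sigma_i=\sigma$ for large $L$, and $\sum G_i\le\liminf G_M$.

By \eqref{massive}, each limit can be cut off at a large radius and transplanted to the round spheres. Hence $\mu\min(\sigma_i,j')-G_i\le\mathcal D(j')$ for every $j'$.

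If all the $\sigma_i$ were smaller than $j$, we would get $\mu\sigma_i\le G_i$ for each $i$. Then $\mu\sigma\le G_M+o(1)$, contradicting $\mathcal D(j)>0$. So $\sigma_i\ge j$ for some $i$. For this index,
\[
G_i\ge\mu j-\mathcal D(j)=\lim\min\mathcal F_L^0\ge\limsup G_M . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_R3}]
Apply Lemma \ref{lemma_one} to minimizers of $\mathcal F_L^0$. They converge smoothly on compact sets to a finite-energy solution $(\psi,A)$ in $\R^3$. Its link is nonempty, so $D_A\psi\not\equiv0$. The last assertion of Proposition \ref{prop_min} is uniform in $L$ and passes to the limit. This gives \eqref{stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_ball}]
Let $(\psi,A)$ be the solution just obtained, and let $B=\curl A$. The derivative of its energy under a variation $h$ of the metric is $-\frac12\int\langle\mathsf T,h\rangle$, where
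\[
\mathsf T=\mathrm{Re}\big(D_A\psi\otimes\overline{D_A\psi}\big)-\Big(\frac12|D_A\psi|^2+W\Big)\mathrm{Id}+\kappa^2\Big(\frac12|B|^2\mathrm{Id}-B\otimes B\Big).
\]
For a unit vector $b$ parallel to $B$ we have $\operatorname{tr}\mathsf T+\mathsf T(b,b)\le-4W$. Also $W\not\equiv0$, since $|\psi|\equiv1$ would force $D_A\psi\equiv0$. So $\mathsf T\ne0$ at some point, which we place at $o$ by rotating the spheres. Choose $h$ supported in $B_1(o)$ with $\int\langle\mathsf T,h\rangle>0$. Using the round minimizers as competitors, we get
\begin{equation}\label{gain}
\min\mathcal F_L\le\min\mathcal F_L^0-c\delta .
\end{equation}

Let $(\psi_L,A_L)$ minimize $\mathcal F_L$, and let $e_L$ be its energy in $B_1(o)$. Then
\[
\min\mathcal F_L\ge\min\mathcal F_L^0-2\delta^2-C\delta e_L .
\]
By \eqref{gain}, $e_L$ is bounded below. Lemma \ref{lemma_one} then shows that, along a subsequence, all the energy stays at bounded distance from $o$. By \eqref{zero_energy} and the gradient bound, there is $R_0$ such that the link lies in $B_{R_0}(o)$ and $|\psi_L|\ge3/4$ in $\Omega\setminus B_{R_0}(o)$.

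Using \eqref{massive}, cut the pair off to $(1,0)$ at radius $\alpha L/2$. The new pair lies in $\mathcal A$ and has the same $\sigma$. By minimality, the part of $G_\Omega(\psi_L,A_L)$ outside $B_{\alpha L/2}(o)$ is $O(e^{-cL})$. In a suitable gauge, $A_L$ is therefore exponentially small in $L^2(M\setminus B_{\alpha L/2})$. In the same gauge, $\psi_L$ is exponentially close to a unimodular constant in $H^1(\Omega\setminus B_{\alpha L/2})$.

Redefine $\psi_L$ outside $\Omega$ by reflecting across $\partial\Omega$ and cutting off to that constant. This changes neither $G_\Omega$ nor $\sigma$, and now $\mathcal O<\delta^2$ for large $L$. The new pair is still a minimizer of $\mathcal F_L$, and $\widehat G=G_\Omega$ in a neighborhood of it. By Proposition \ref{prop_min}, it solves \eqref{pb_GL} and satisfies \eqref{stable}. Its link is nonempty, so it is a stable pattern.
\end{proof}

\section{Further remarks}\label{sect_remarks}
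Dimension three enters through the balance of the terms in \eqref{G_def}. By scaling, a finite-energy solution in $\R^d$ satisfies
\[
(d-2)\int|D_A\psi|^2+2d\int W(\psi)=(4-d)\kappa^2\int|dA|^2 .
\]
So Theorem \ref{teo_R3} is false for $d\ge4$. For $d=3$ the identity says that magnetic pressure balances the tension of the vortex lines. The constant $\kappa_0$ comes from compactness arguments, and we have no estimate for it.

In Theorem \ref{teo_ball} the perturbation of the metric does not create the pattern. It only holds the pattern in place against its exponentially weak interaction with $\partial\Omega$. In a Euclidean convex domain this device is not available. Whether bounded convex domains of $\R^3$ can carry stable patterns is not decided by our results. Theorem \ref{teo_ball} shows, however, that a non-existence proof would have to break down under arbitrarily $C^2$-small, positively curved perturbations of the ball.

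\appendix
\section{Asymptotic estimates for the phase}\label{appendix}

\begin{proof}[Proof of Proposition \ref{prop_phase}]
The field $J_n=\langle iu_n,\nabla u_n\rangle/K_n$ is divergence free. By (F4) and scaling,
\begin{equation}\label{jac}
\Big|\int\curl J_n\cdot Z(x/r)\,dx\Big|\le Cr\|Z\|_{C^{1/7}}
\end{equation}
for $Z\in C_c^\infty(B_1;\R^3)$ and $1\le r\le t_n/2$. Let $\xi$ be a cutoff between $B_{t_n/4}$ and $B_{t_n/2}$. Then
\[
\xi J_n=\curl(-\Delta)^{-1}\big(\xi\curl J_n+\nabla\xi\times J_n\big)-\nabla(-\Delta)^{-1}(\nabla\xi\cdot J_n).
\]

Fix $r\ge1$. In $B_r$, the terms containing $\nabla\xi$ are bounded by $Ct_n^{-3}\int_{B_{t_n}}|J_n|\le Ct_n^{-1/2}$. Split $\xi\curl J_n$ into a part supported in $B_{8r}$ and parts supported in dyadic annuli outside $B_{2r}$. By \eqref{jac}, an annulus of radius $\rho$ contributes at most $C/\rho$ in $B_r$. For the central part we use \eqref{jac}, the embedding $W^{1,7/2}\subset C^{1/7}$ and the Calder\'on--Zygmund inequality. Altogether,
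\[
\limsup_n\|J_n\|_{L^q(B_r)}\le Cr^{3/q-1}.
\]
Along a subsequence, $J_n\rightharpoonup J$ in $L^q_{\rm loc}$, and the mean of $|J|$ over $B_r$ is at most $C/r$.

Off the line we have $K_nJ_n=\varrho_n^2(d_n\nabla\varphi+\nabla h_n)$. Integrating over circles around the line gives $|d_n|\le CK_n$. So we may assume that $d_n/K_n\to\bar d$ and that $\nabla h_n/K_n\rightharpoonup\nabla h$ in $L^q_{\rm loc}$ off the line. There $J=\bar d\,\nabla\varphi+\nabla h$.

The distribution $\curl J$ belongs to $W^{-1,q}_{\rm loc}$ and is supported on the line. By a cutoff argument, it annihilates every test field which vanishes on the line. It also annihilates gradients. Hence it is a constant multiple of integration along the line. For some $c$, the field $J-c\nabla\varphi$ is therefore harmonic in $\R^3$, and it vanishes because its means decay. Comparing circulations gives $c=\bar d$ and $\nabla h=0$.

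Since $q>6/5$, Rellich's theorem gives constants $c_n$ such that $(h_n-c_n)/K_n\to0$ in $L^2_{\rm loc}$ off the line. Caccioppoli's inequality for
\[
\diver(\varrho_n^2\nabla h_n)=\diver\big((1-\varrho_n^2)d_n\nabla\varphi\big)
\]
then gives $\nabla h_n/K_n\to0$ in $L^2_{\rm loc}$. Finally,
\[
\Delta\varrho_n=\varrho_n|d_n\nabla\varphi+\nabla h_n|^2-e^{2t_n}\varrho_n(1-\varrho_n^2).
\]
Test this equation with $1-\varrho_n$ times the square of a cutoff. Since $\varrho_n\to1$ locally uniformly, we obtain $\nabla\varrho_n/K_n\to0$ in $L^2_{\rm loc}$. The limits do not depend on the subsequence, so the whole sequence converges.
\end{proof}

\end{document}
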